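\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\sd}{\mathsf d}
\newcommand{\bx}{\mathbf x}
\newcommand{\bw}{\mathbf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\cost}{cost}

\title{Steady states and anomalous conduction for the coupled open KPZ equation}
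\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study systems of KPZ equations on $[0,L]$ with trilinear coupling and arbitrary inhomogeneous Neumann data. These are the equations of nonlinear fluctuating hydrodynamics between two reservoirs, and in general they have neither a Hopf--Cole transform nor a comparison principle. We construct the Markov semigroup on the measure class of white noise and show that it has a unique invariant measure there, which attracts almost every initial condition exponentially fast in total variation. We then prove that Fourier's law fails in this steady state. The conductivity of a linearly degenerate heat mode lies between $L^{1/6}$ and $L^{2/3}$ if some sound speed depends on that mode, and is $O(\log L)$ otherwise. For a family without sound self-coupling we obtain the exact exponent $1/2$.
\end{abstract}

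\section{Introduction}

The coupled open KPZ equation is the following formal system for a height function $h:\R_+\times[0,L]\to\R^n$:
\begin{equation}\label{kpz}
\partial_t h=D\partial_x^2h-F(\partial_xh)+\sqrt{2D}\,\xi,\qquad \partial_xh(t,0)=A,\qquad \partial_xh(t,L)=B.
\end{equation}
Here $A,B\in\R^n$, the matrix $D$ is symmetric and positive definite, and $\xi$ is an $\R^n$-valued space-time white noise. The flux is $F=\nabla\Phi$ for a polynomial $\Phi$ of degree at most three. Thus
\[
F(u+v)=F(u)+F'(u)v+\Gamma(v,v),\qquad \Gamma:=\tfrac12\nabla^3\Phi,
\]
where $F'(u)$ is a symmetric matrix and $\Gamma(v,v')\cdot v''=\Gamma(v,v',v'')$ is fully symmetric. This is the \emph{trilinear condition}, under which white noise is invariant for the slope $u=\partial_xh$ on the circle \cite{FH}. The slope describes $n$ conserved densities in contact with reservoirs at densities $A$ and $B$.

For $n=1$ the steady state is well understood. It was constructed in \cite{CK} and described in \cite{BLD,BKWW,BCY}, with more recent proofs in \cite{DGR,SY}. Building on the strong Feller property from \cite{KM}, Parekh \cite{Par} proved uniqueness and exponential mixing for all boundary parameters. All of these works use integrability or the Hopf--Cole transform, and neither is available for general systems.

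For $n\ge2$, well-posedness is known on the circle \cite{FH,GP}, and on an interval with homogeneous boundary conditions \cite{GPP}. In both cases the invariant measure is Gaussian. Much of the physical interest, however, lies in the case $A\ne B$. Coupled Burgers equations are the standard effective model of one-dimensional systems with several conservation laws \cite{vB,Spohn}, and such systems are expected to violate Fourier's law: the conductivity of a sample of length $L$ should grow like $L^{1/3}$, or like $L^{1/2}$ in a special class \cite{NR,Spohn}. Spohn and Stoltz \cite{SS} classified the two-component equations by mode-coupling theory, and left steady states with open boundaries as a challenge. Anomalous conduction between reservoirs has been analyzed for harmonic chains with conservative noise, where the two-point functions solve closed equations \cite{LMP,KO}. For nonlinear models there are lower bounds on equilibrium Green--Kubo integrals in infinite volume \cite{LQSY,BG}.

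The present work constructs the steady state of \eqref{kpz} for all parameters, and proves a power-law violation of Fourier's law in it. We are not aware of an earlier result of either kind for \eqref{kpz}, apart from systems that reduce to the scalar or the linear equation.

We first say what we mean by a solution. The slope takes values in $\mathcal X=H^{-1}((0,L);\R^n)$, and $\mu$ denotes the law of white noise on $\mathcal X$. Let $s_j(x)=\sqrt{2/L}\sin(\pi jx/L)$, let $H_N$ be the space of $\R^n$-valued combinations of $s_1,\dots,s_N$, and let $\Pi_N$ be the orthogonal projection onto $H_N$. Let $m_0$ be the affine function with $m_0(0)=A$ and $m_0(L)=B$. The Wick-ordered Galerkin approximation of the slope is the diffusion on $m_0+H_N$ given by
\begin{equation}\label{gal}
\partial_tu=\Pi_N\partial_x\big[D\partial_xu-F_N(x,u)+\sqrt{2D}\,\xi\big],\qquad F_N(x,u):=F(u)-\tfrac12\Delta F\sum_{j\le N}s_j(x)^2 .
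\end{equation}
Here $\Delta F$ is a constant vector. This diffusion is elliptic, and it does not explode because $\int v\cdot\partial_x\Gamma(v,v)\,dx=0$ for $v\in H_N$. We write $\fP^N_t$ for its semigroup and put $u^{(N)}=m_0+\Pi_N(u-m_0)$. A measure on $m_0+H_N$ is regarded as a measure on $\mathcal X$ by giving the higher modes of $u-m_0$ independent standard Gaussian laws.

\begin{thm}[Existence, uniqueness and mixing]\label{main1}
Fix any $n,L,D,\Phi,A,B$.
\begin{enumerate}
\item There is a Markov semigroup $(\fP_t)$ on $L^\infty(\mu)$, with transition densities relative to $\mu$ for $t>0$, such that $\fP_t^Ng(u^{(N)})\to\fP_tg(u)$ in $\mu$-probability for every bounded measurable function $g$ of finitely many Fourier modes.
\item There is exactly one invariant probability measure $\rho_{A,B}\ll\mu$. Its density is almost everywhere positive and lies in $L^q(\mu)$ for all $q<\infty$. For large $N$ the diffusion \eqref{gal} has a unique invariant probability measure $\rho^N_{A,B}$, and $\rho^N_{A,B}\to\rho_{A,B}$ in total variation.
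\item There exist $C,c>0$ such that every probability measure $\nu\ll\mu$ satisfies
\[
\|\fP_t^*\nu-\rho_{A,B}\|_{TV}\le Ce^{-ct}\,\|d\nu/d\mu\|_{L^2(\mu)} .
\]
The left side tends to zero even if the right side is infinite. For $\mu$-almost every $u$ there is $C(u)<\infty$ with $\|\fP_k^*\delta_u-\rho_{A,B}\|_{TV}\le C(u)e^{-ck}$ for all $k\in\mathbb N$.
\end{enumerate}
\end{thm}

This is proved in Section \ref{sec3}. The semigroup also has a description without any cutoff, as the unique finite-energy solution of the Kolmogorov equation (Proposition \ref{kolm}). We will see that the steady current
\begin{equation}\label{curr}
J_L(A,B):=\lim_{N\to\infty}\frac1L\int_0^L\!\!\int\big[F_N(x,u^{(N)}(x))-D\partial_xu^{(N)}(x)\big]\,\rho^N_{A,B}(du)\,dx
\end{equation}
exists as well. Up to sign, it is the growth velocity of $h$.

We now turn to the dependence on $L$. Fix $\bar u\in\R^n$ and put $V=F'(\bar u)$. The eigenvalues of $V$ are the characteristic speeds. A \emph{heat mode} is a unit vector $\theta\in\ker V$, and the eigenvectors with nonzero speed are the \emph{sound modes}. Following \cite{BLR}, the conductivity of $\theta$ is
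\begin{equation}\label{kappa}
\kappa_L:=L\,\frac{d}{d\epsilon}\Big|_{\epsilon=0}\theta\cdot J_L(\bar u+\epsilon\theta,\bar u).
\end{equation}
Fourier's law asserts that $\kappa_L$ has a finite limit as $L\to\infty$. Let $\Lambda$ be the symmetric matrix $\Gamma(\theta,\cdot,\cdot)$, and let $\Lambda_w$ be its compression to the eigenspace $\ker(V-w)$. Since $F'(\bar u+\epsilon\theta)=V+2\epsilon\Lambda$, the block $\Lambda_w$ vanishes exactly when the speed $w$ is independent of the heat mode to first order. If $\Lambda_0=0$, we call $\theta$ \emph{linearly degenerate}. The pattern of couplings in an anharmonic chain is $\Lambda_0=0$, with $\Lambda_w\ne0$ for both sound speeds \cite{Spohn}.

\begin{thm}[Failure of Fourier's law]\label{main2}
The derivative \eqref{kappa} exists. There are $C,c>0$ such that the following hold for all $L\ge4$.
\begin{enumerate}
\item If $\Lambda_w\ne0$ for some speed $w\ne0$, then $\kappa_L\ge cL^{1/6}$.
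\item If $\Lambda_0=0$, then $\kappa_L\le CL^{2/3}$.
\item If $\Lambda_w=0$ for every speed $w$, then $\kappa_L\le C\log L$.
\end{enumerate}
In particular, the conductivity of a linearly degenerate heat mode grows at least like a positive power of $L$ if and only if some sound speed depends on that mode to first order.
\end{thm}

The nonlinearity is fixed here and need not be small, and the speeds need not be distinct. For one family we can also determine the exponent. When $n=2$, it belongs to the class of \cite{SS} with a diffusive sound peak and a $3/2$-L\'evy heat peak.

\begin{thm}[An exact exponent]\label{main3}
Write $u=(u_0,\dots,u_{n-1})$ and let
\[
\Phi(u)=\sum_{\alpha=1}^{n-1}\big(\tfrac12w_\alpha+\gamma_\alpha u_0\big)u_\alpha^2,
\]
where every $w_\alpha$ is nonzero and some $\gamma_\alpha$ is nonzero. Take $\bar u=0$ and $\theta=(1,0,\dots,0)$. Then there are $C,c>0$ such that for all $L\ge4$
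\[
c\sqrt{L/\log L}\le\kappa_L\le C\sqrt{L\log L}.
\]
\end{thm}

Both results are proved in Section \ref{sec4}. They have the following limitations. We do not obtain the exponent $1/3$ predicted for generic couplings; see Remark \ref{gap}. The conductivity is a linear response coefficient, although Theorem \ref{main1} holds arbitrarily far from equilibrium. Unlike the scalar result of \cite{Par}, our mixing statement covers almost every initial condition rather than every one. Finally, we do not identify our process with a pathwise solution in the sense of \cite{GH}.

Let us describe the proofs and the origin of the ideas. We study the generator in Wiener chaos, as in \cite{GP,GPP}, and the commutator with the number operator in Proposition \ref{kolm} is a form of their method. When $A\ne B$ the Gaussian measure is no longer invariant, and the generator acquires an unbounded potential of the same strength as the dissipation. We make this potential small by centering the Gaussian on a profile with a thin boundary layer. This is the device introduced by Hopf \cite{Hopf} for the Navier--Stokes equations. The compact state space and the strong Feller property used in \cite{Par} are replaced by a Hilbert--Schmidt bound and by Nash's logarithmic estimate \cite{Nash}. The spectral gap then follows, as in \cite{Par}, from compactness on the space of measures of total mass zero.

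For the conductivity we use variational bounds in the spirit of \cite{LQSY,BG}. Those works have a positive resolvent parameter that absorbs errors at low frequency. In a steady state this parameter is zero. Our substitute is Lemma \ref{transport}, which carries the errors to the boundary along the sound characteristics. The test function for the lower bound is the energy of long sound waves, corrected by a cubic term obtained in this way.

\medskip\noindent\textbf{Outline:} Section \ref{sec2} constructs the semigroup. Section \ref{sec3} proves Theorem \ref{main1}. Section \ref{sec4} proves Theorems \ref{main2} and \ref{main3}.

\section{Properties of the generator and well-posedness of its Markov semigroup}\label{sec2}

In this section and the next, constants may depend on all the parameters, including $L$, but not on $N$.

Call $m$ a \emph{profile} if $m\in m_0+H_N$ for some $N$. Given a profile, put $v=u-m$ and let $\mu_m$ be the law of $u$ when $v$ is white noise. By the Cameron--Martin theorem $\mu_m$ is equivalent to $\mu$, and both relative densities have finite moments of all orders. The symbols $\E$, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2=L^2(\mu_m)$. Let $\cC_N$ be the polynomials in the first $N$ modes, let $\cC=\bigcup_N\cC_N$, and let $\mathsf E_N$ be conditional expectation given the first $N$ modes.

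Write $a_x$ for the $\R^n$-valued Malliavin derivative, $a_x^*$ for its adjoint, and $\mathcal N=\int a_x^*\cdot a_x\,dx$ for the number operator. For $f\in\cC$ the function $x\mapsto a_xf$ vanishes at $0$ and $L$. Define
\[
\|f\|_1^2=\int_0^L\|\partial_xa_xf\|^2dx,\qquad \cE(f)=\int_0^L\|D^{1/2}\partial_xa_xf\|^2dx.
\]
These are comparable, with constants depending only on $D$. Let $\cH^1$ be the completion of $\cC$ in the norm $(\|f\|^2+\|f\|_1^2)^{1/2}$, and let $\cH^{-1}$ be its dual. For $R\in\cH^{-1}$ with $\la R,1\ra=0$, put $\|R\|_{-1}=\sup\{\la R,f\ra:\|f\|_1\le1\}$.

Let $\mathcal S$ be the Ornstein--Uhlenbeck operator with $\la f,-\mathcal Sf\ra=\cE(f)$. It is diagonalized by Hermite polynomials. If $\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues of $-\mathcal S$ and $d_\alpha$ are those of $D$, then
\begin{equation}\label{trace}
\sum_j e^{-s\lambda_j}=\prod_{\alpha}\prod_{k\ge1}\big(1-e^{-sd_\alpha\pi^2k^2/L^2}\big)^{-1}<\infty\qquad\text{for all }s>0.
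\end{equation}
In particular $\cH^1$ embeds compactly in $L^2$. The Gaussian Poincar\'e and logarithmic Sobolev inequalities \cite{Gross} give
\begin{equation}\label{lsi}
\operatorname{Var}(f)\le C_0\,\cE(f),\qquad \operatorname{Ent}(f^2)\le C_0\,\cE(f).
\end{equation}

Put $W=F'(m)$ and $r=F(m)-Dm'$. If $m\in m_0+H_N$, then the generator of \eqref{gal} is
\[
\cL_Nf=\mathcal Sf+\int_0^L\partial_xa_xf\cdot\big(r+W\Pi_Nv+\wick{\Gamma(\Pi_Nv,\Pi_Nv)}\big)\,dx,
\]
where the colons denote Wick ordering. Substitute $v=a+a^*$, with all creation operators on the left. By the symmetry of $\Gamma$ and $W$, and integration by parts in $x$,
\[
\int\Gamma(a,a,\partial a)=0,\qquad 2\int\Gamma(a^*,a,\partial a)=-\int\Gamma(\partial a^*,a,a),\qquad \int a\cdot W\partial a=-\int\Gamma(m',a,a).
\]
Hence $\la g,\cL_Nf\ra=\la g,\cL f\ra$ for $f,g\in\cC_N$, where $\cL=\mathcal S+\cG-\cG^*+\cK$ does not depend on $N$ and
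\begin{equation}\label{gen}
\cG=\int\Gamma(a^*,a^*,\partial a),\qquad \cK=\int a^*\cdot W\partial a-\int\Gamma(m',a,a)+\int r\cdot\partial a.
\end{equation}
The failure of $\mu_m$ to be invariant is measured by
\begin{equation}\label{U}
U:=\cL^*1=-\int\wick{\Gamma(m',v,v)}\,dx-\int r'\cdot v\,dx .
\end{equation}
Since $\cL_N-\mathcal S$ is a first-order operator, the symmetric part of $\cL$ is the form
\[
\fs(f,g):=\tfrac12\la g,\cL f\ra+\tfrac12\la f,\cL g\ra=-\cE(f,g)+\tfrac12\la U,fg\ra .
\]
Let $\sd(x)=\min(x,L-x)$ and $\omega(m)=\int_0^L|m'|\,\sd\,dx$.

\begin{lem}[Bounds on the generator]\label{bounds}
Each of the three terms of $\cK$ is bounded from $\cH^1$ to $\cH^{-1}$, and
\[
|\la g,\cG f\ra|\le C\|\mathcal N^{1/2}g\|_1\|f\|_1.
\]
In particular $U\in\cH^{-1}$ and $\fs$ is a bounded form on $\cH^1$. For every $\eta>0$ there is $\omega_0>0$ such that every profile with $\omega(m)\le\omega_0$ satisfies
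\begin{equation}\label{hopf}
|\la U,f^2\ra|\le\eta\,\cE(f)+C_{m,\eta}\|f\|^2,\qquad f\in\cC .
\end{equation}
Such profiles exist for all $A,B$.
\end{lem}

\begin{proof}
The boundary condition and Cauchy--Schwarz give
\begin{equation}\label{hardy}
\|a_xf\|^2\le\sd(x)\|f\|_1^2 .
\end{equation}
This bounds the first term of $\cK$, and the third is immediate. Applying \eqref{hardy} to $a_xg$ gives $\int\|a_xa_xg\|^2dx\le L\|\mathcal N^{1/2}g\|_1^2$, which is the bound on $\cG$.

For the middle term of $\cK$, let $G$ be the Dirichlet Green function. Then $a_xf=\int\partial_yG(x,y)\,\partial_ya_yf\,dy$ and $\int|\partial_yG(x,y)|^2dy\le\sd(x)$. Put $k_y(x)=\partial_yG(x,y)\,\Gamma(m'(x),\cdot,\cdot)$ and $a(k)=\int k(x)a_x\,dx$. We have
\[
\Big\la g,\int\Gamma(m',a,a)f\Big\ra=\int\la a^*(k_y)g,\partial_ya_yf\ra\,dy .
\]
The commutation relations give $\|a^*(k)g\|^2=\|k\|_{L^2(dx)}^2\|g\|^2+\|a(k)g\|^2$. By Minkowski's inequality and \eqref{hardy},
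\[
\Big(\int\|a(k_y)g\|^2dy\Big)^{1/2}\le C\int|m'(x)|\,\sd(x)^{1/2}\|a_xg\|\,dx\le C\omega(m)\|g\|_1,
\]
with $C$ depending only on $\Gamma$. So the middle term is at most $(C\omega(m)\|g\|_1+C_m\|g\|)\|f\|_1$.

Next, $\la U,f^2\ra=2\la f,\cK f\ra$. When $g=f$, integration by parts turns the first term of $\cK$ into $-\int\E\,\Gamma(m',a_xf,a_xf)\,dx$. By \eqref{hardy} this is at most $C\omega(m)\|f\|_1^2$ in absolute value. Altogether
\[
|\la U,f^2\ra|\le C\omega(m)\|f\|_1^2+C_m\|f\|\|f\|_1,
\]
which implies \eqref{hopf}.

Finally, the function that passes linearly from $A$ to $B$ on $[0,\delta]$ and then stays constant has $\omega\le|A-B|\delta$. It is a limit of profiles in $H^1(0,L)$, and $\omega$ is continuous in that norm.
\end{proof}

From now on $m$ is a profile satisfying \eqref{hopf} with $\eta\le1$, so that
\begin{equation}\label{coer}
\fs(f,f)\le-\tfrac12\cE(f)+C\|f\|^2 .
\end{equation}
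Let $\cM$ be $\cL$ or $\cL^*$. For $f\in\cH^1$, the expression $\cM f$ is understood by testing against $\cC$, or equivalently against elements of $\cH^1$ with finite chaos expansion. A \emph{solution} of $\partial_tg=\cM g$ is a function $g\in L^2_{\rm loc}([0,\infty);\cH^1)$ such that
\[
\la g_t,\phi\ra=\la g_0,\phi\ra+\int_0^t\la g_s,\cM^*\phi\ra\,ds\qquad\text{for all }\phi\in\cC.
\]

\begin{prop}[The Kolmogorov equations]\label{kolm}
For every $g_0\in L^2$ there is a unique solution, and it is continuous with values in $L^2$. Any two solutions satisfy
\begin{equation}\label{energy}
\tfrac{d}{dt}\la f_t,g_t\ra=2\fs(f_t,g_t).
\end{equation}
The solution semigroups $\fP_t$ for $\cL$ and $\fP_t^*$ for $\cL^*$ are adjoint to each other. If $f\in\cH^1$ and $\cM f\in\cH^{-1}$, then $\la\cM f,f\ra=\fs(f,f)$. All of this also holds for $\cL_N$ on $\mathsf E_NL^2$.
\end{prop}

\begin{proof}
For existence, solve the equation projected onto an increasing sequence of finite-dimensional subspaces that exhaust $\cC$. By \eqref{coer} the solutions are bounded in $L^\infty_tL^2\cap L^2_t\cH^1$ on bounded time intervals. Any weak limit is a solution, because $\cM^*\phi\in\cH^{-1}$.

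Let $\Theta_M=\min\{1,(2-\mathcal N/M)_+\}$. By Lemma \ref{bounds}, $\cM$ is a finite sum of pieces, each of which shifts the chaos degree by a fixed amount of size at most two. On the $k$th chaos, each piece has norm $O(\sqrt{k+1})$ from $\cH^1$ to $\cH^{-1}$. Commuting with $\Theta_M$ multiplies a piece by $O(1/M)$ and annihilates it for $k>2M+2$. Different chaoses are orthogonal in $\cH^{\pm1}$, so
\[
\big\|[\Theta_M,\cM]\big\|_{\cH^1\to\cH^{-1}}\le CM^{-1/2}.
\]
If $g$ is a solution, then $g^M=\Theta_Mg$ satisfies $\partial_tg^M=\cM g^M+[\Theta_M,\cM]g$ in $L^2_t\cH^{-1}$. The usual product rule for the triple $\cH^1\subset L^2\subset\cH^{-1}$ therefore applies to $g^M$. As $M\to\infty$ we have $g^M\to g$ in $L^2_t\cH^1$, while the commutator tends to zero in $L^2_t\cH^{-1}$. Since $\fs$ is bounded, the product rule shows that $g^M$ is Cauchy in $C_tL^2$, and it gives \eqref{energy} in the limit. Uniqueness follows from \eqref{energy} and \eqref{coer}.

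If $f$ solves the equation for $\cL^*$ and $g$ solves the one for $\cL$, the same computation shows that $\la f_s,g_{t-s}\ra$ is constant in $s$. This is the adjointness. The static identity follows from $\cM\Theta_Mf\to\cM f$ in $\cH^{-1}$. The proof for $\cL_N$ is identical.
\end{proof}

The next proposition connects these solutions with \eqref{gal}. It also supplies a chain rule, which we will only use at finite $N$. We write $|\nabla g|_D^2=\int|D^{1/2}\partial_xa_xg|^2dx$.

\begin{prop}[Convergence of the approximations]\label{conv}
Let $g$ be bounded and measurable, and put $g^N_t=\fP^N_t\mathsf E_Ng$ for large $N$. If $\beta$ is smooth on an interval containing the closure of the range of $g$, then
\begin{equation}\label{chain}
\tfrac{d}{dt}\E\beta(g_t^N)=-\E\big[\beta''(g_t^N)|\nabla g^N_t|_D^2\big]+\la U,\beta(g^N_t)\ra .
\end{equation}
Moreover $g_t^N\to\fP_tg$ in $L^2$, locally uniformly in $t$. Consequently $\fP_t$ is a Markov semigroup, and its action on bounded functions does not depend on $m$.
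\end{prop}

\begin{proof}
By ellipticity, $g^N_t$ is a bounded smooth solution of $\partial_tg^N=\cL_Ng^N$ for $t>0$, and it converges in measure to $\mathsf E_Ng$ as $t\to0$. Thus $(\partial_t-\cL_N)\beta(g^N)=-\beta''(g^N)|\nabla g^N|_D^2$. Integrate this against $\zeta(v/R)\,d\mu_m$, where $\zeta$ is a smooth cutoff on $H_N$, and move $\cL_N$ onto the cutoff. The coefficients of $\cL_N^*$ are polynomials, so $\cL_N^*\zeta(\cdot/R)\to\mathsf E_NU$ in $L^1$ as $R\to\infty$. Taking $\beta(z)=z^2$ first shows that $g^N\in L^2_t\cH^1$. Dominated convergence then gives \eqref{chain} for general $\beta$. Testing against $\zeta(\cdot/R)\phi$ shows that $g^N$ is the solution for $\cL_N$ in Proposition \ref{kolm}.

By \eqref{energy} and \eqref{coer}, $g^N$ is bounded in $L^\infty_tL^2\cap L^2_t\cH^1$ on bounded time intervals. For $\phi\in\cC$ and large $N$ we have $\frac d{dt}\la g^N,\phi\ra=\la g^N,\cL^*\phi\ra$. These pairings are therefore equicontinuous, and every limit point is a solution for $\cL$. By uniqueness, $g_t^N\to\fP_tg$ weakly, locally uniformly in $t$. The compact embedding of $\cH^1$ upgrades this to strong convergence in $L^2_tL^2$. The functions $e^{-2Ct}\|g^N_t\|^2$ are nonincreasing, and they converge in $L^1(dt)$ and at $t=0$ to a continuous function. Hence they converge locally uniformly, which proves the strong convergence.

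Finally, for any two profiles and all large $N$, the function $\fP^N_t\mathsf E_Ng$ is the same for both.
\end{proof}

For fixed $N$, the bound \eqref{hopf} extends to all $f\in\mathsf E_N\cH^1$. Indeed $\mathsf E_NU$ is a quadratic polynomial, and multiplication by a coordinate is bounded from $\cH^1$ to $L^2$.

\section{A compactness argument and proof of Theorem \ref{main1}}\label{sec3}

We begin with the two properties of the semigroup that produce the spectral gap. The first is obtained from the contraction of volumes, as in the theory of attractors \cite{Temam}.

\begin{lem}[Transition densities]\label{HS}
For every $t>0$ the operator $\fP_t$ is Hilbert--Schmidt on $L^2$.
\end{lem}

\begin{proof}
Take orthonormal $\phi_1,\dots,\phi_k$, and let $\Delta_t$ be the Gram determinant of $\fP_t\phi_1,\dots,\fP_t\phi_k$. While $\Delta_t>0$, let $o_1,\dots,o_k$ be an orthonormal basis of their span. By \eqref{energy}, \eqref{coer} and the variational principle for sums of eigenvalues,
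\[
\tfrac d{dt}\log\Delta_t=2\sum_{j\le k}\fs(o_j,o_j)\le2Ck-\sum_{j\le k}\lambda_j .
\]
If $\Delta_t$ reaches zero, it stays there. By the max-min formula, the $k$th singular value of $\fP_t$ is therefore at most $\exp\big(Ct-\frac t{2k}\sum_{j\le k}\lambda_j\big)$. By \eqref{trace}, $\lambda_j/\log j\to\infty$. So the singular values decay faster than any power of $k$.
\end{proof}

\begin{lem}[Strict positivity]\label{pos}
If $g\ge0$ is not almost everywhere zero and $t>0$, then $\fP_tg>0$ almost everywhere. The same holds for $\fP_t^*$.
\end{lem}

\begin{proof}
We may assume $g\le1$. By Proposition \ref{conv} and strong continuity, there are $\delta,t_0>0$ such that $\mu_m(g^N_t\ge\delta)\ge\delta$ for all $t\le t_0$ and all large $N$. Put $f_t=\log(g_t^N+\epsilon)$ and $Y(t)=\E f_t$. Since $\|U\|_{-1}<\infty$, \eqref{chain} gives
\[
Y'=\cE(f_t)+\la U,f_t\ra\ge\tfrac12\cE(f_t)-C .
\]
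For $t\le t_0$ we have $\operatorname{Var}(f_t)\ge\delta(\log\delta-Y)_+^2$. By \eqref{lsi}, it follows that
\[
Y'\ge c(\log\delta-Y)_+^2-C.
\]
This inequality bounds $Y(t)$ from below for $0<t\le t_0$, independently of $Y(0)$. For later times we use $Y'\ge-C$. Thus $Y(t)\ge-C(t)$ uniformly in $N$ and $\epsilon$. Letting $N\to\infty$ and then $\epsilon\to0$ gives $\E\log\fP_tg>-\infty$. The statement for $\fP_t^*$ follows by duality.
\end{proof}

\begin{prop}[Spectral gap]\label{gapprop}
There is a strictly positive probability density $\varrho\in\cH^1$ with $\cL^*\varrho=0$, and there are $C,c>0$ such that
\begin{equation}\label{l2gap}
\|\fP_t^*f-\varrho\,\E f\|\le Ce^{-ct}\|f\|,\qquad f\in L^2 .
\end{equation}
\end{prop}

\begin{proof}
The operator $\fP_1^*$ preserves positivity and integrals. If $z\ne0$ is real and has mean zero, then $\fP_1^*z_+$ and $\fP_1^*z_-$ are both strictly positive, so $\E|\fP_1^*z|<\E|z|$. The same holds for complex $z\ne0$ of mean zero, since $|z|=\frac14\int_0^{2\pi}|\operatorname{Re}(e^{i\tau}z)|\,d\tau$. Hence every eigenvalue of $\fP_1^*$ on the mean-zero subspace has modulus less than one. By Lemma \ref{HS} this operator is compact, so its spectral radius on that subspace is less than one.

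It follows that $\|\fP_t^*z\|\le Ce^{-ct}\|z\|$ whenever $\E z=0$. In particular $\fP_t^*1$ converges in $L^2$ to an invariant probability density $\varrho$, and \eqref{l2gap} holds. Lemma \ref{pos} gives $\varrho>0$. Since $\varrho$ is a constant solution of $\partial_tf=\cL^*f$, it lies in $\cH^1$ and satisfies $\cL^*\varrho=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (1) is contained in Proposition \ref{conv} and Lemma \ref{HS}. We put $\rho_{A,B}=\varrho\,\mu_m$ and prove the rest in three steps.

\medskip\noindent\textit{Step 1: mixing and uniqueness.}
Let $|g|\le1$ and put $z=\fP_tg-\int g\,d\rho_{A,B}$. The dual form of \eqref{l2gap} gives $\|z\|\le Ce^{-ct}$. Since $|z|\le2$,
\[
\|z\|_{L^2(\mu)}\le C\|z\|_{L^4(\mu_m)}\le Ce^{-ct/2}.
\]
This proves the displayed bound in part (3), after renaming $c$. Convergence for every $\nu\ll\mu$ follows by approximating the density in $L^1$. This gives uniqueness, and it shows that $\rho_{A,B}$ does not depend on $m$. By Lemma \ref{HS}, $\fP_1^*\delta_u$ has a density in $L^2(\mu_m)$ for almost every $u$. Applying \eqref{l2gap} to that density finishes part (3).

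\medskip\noindent\textit{Step 2: integrability.}
Fix $p_0\in(1,2)$, and choose the profile so that \eqref{hopf} holds with $\eta\le p_0-1$. We follow the computation of Gross \cite{Gross}. Let $g$ be bounded above and away from zero. Put $p=p(t)=p_0+(p_0-1)t/C_0$ and $f=(g^N_t)^{p/2}$. As long as $p\le2$, \eqref{chain} gives
\[
\frac d{dt}\log\|g^N_t\|_{L^p}=\frac1{p\|f\|^2}\Big[\frac{p'}{p}\operatorname{Ent}(f^2)-\frac{4(p-1)}p\cE(f)+\la U,f^2\ra\Big]\le C.
\]
The inequality follows from \eqref{lsi} and \eqref{hopf}, since $4(p-1)/p\ge2(p_0-1)$. Let $T$ be the time at which $p=2$. Letting $N\to\infty$, we obtain $\|\fP_Tg\|\le C\|g\|_{L^{p_0}}$. Therefore
\[
\la\varrho,g\ra=\la\varrho,\fP_Tg\ra\le C\|g\|_{L^{p_0}},
\]
so $\varrho\in L^{p_0/(p_0-1)}(\mu_m)$. Since $p_0>1$ is arbitrary, H\"older's inequality shows that $d\rho_{A,B}/d\mu\in L^q(\mu)$ for all $q<\infty$.

\medskip\noindent\textit{Step 3: the approximate steady states.}
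The preceding arguments apply also to $\cL_N$. They produce an invariant density $\varrho_N\in\mathsf E_N\cH^1$, and by ellipticity it gives the only invariant probability measure of \eqref{gal}. Since $\fs(\varrho_N,\varrho_N)=0$, \eqref{coer} shows that $\varrho_N/\|\varrho_N\|$ is bounded in $\cH^1$. Every limit point in $L^2$ is a nonnegative unit vector annihilated by $\cL^*$, and is thus a positive multiple of $\varrho$. Normalizing by the integral, we find that $\varrho_N\to\varrho$ strongly in $L^2$ and weakly in $\cH^1$. This completes part (2).
\end{proof}

The bound $\int\|a_xa_xg\|^2dx\le L\|\mathcal N^{1/2}g\|_1^2$ shows that $\int\wick{\Gamma(v,v)}\,dx\in\cH^{-1}$. By Step 3, the limit \eqref{curr} therefore exists and is given by
\begin{equation}\label{J}
L\,J_L(A,B)=D(A-B)+\Big\la\varrho,\int_0^L\big(F(m)+Wv+\wick{\Gamma(v,v)}\big)\,dx\Big\ra .
\end{equation}

\section{Transport of test functions and proof of Theorems \ref{main2} and \ref{main3}}\label{sec4}

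From now on $\cL$ denotes the generator at equilibrium, with $A=B=m=\bar u$. By \eqref{gen} we have $U=0$ and
\[
\cL=\mathcal S+\cB,\qquad \cB=\mathcal T+\cG-\cG^*,\qquad \mathcal T=\int a^*\cdot V\partial a .
\]
The nonlinear part of the total heat current is $Q=\int_0^L\wick{v\cdot\Lambda v}\,dx$. For $f\in\cH^1$ with finite chaos expansion, and $R\in\cH^{-1}$ of mean zero, define
\[
\cost(f,R):=\|f\|_1+\|\cB f-R\|_{-1}.
\]
This is a seminorm in the pair $(f,R)$. The notation $\lesssim$ hides constants that do not depend on $L\ge4$ or on the length scales introduced below.

\begin{prop}[Linear response]\label{lr}
The derivative \eqref{kappa} exists. There is $\chi\in\cH^1$ with $-\cL^*\chi=Q$, and
\[
\kappa_L=\theta\cdot D\theta+L^{-1}\cE(\chi).
\]
For all $f,g\in\cH^1$ with finite chaos expansions and $f$ nonconstant,
\begin{equation}\label{var}
\frac{\la Q,f\ra^2}{\cost(f,0)^2}\lesssim\cE(\chi)\lesssim\cost(g,Q)^2 .
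\end{equation}
\end{prop}

\begin{proof}
In this paragraph and the next, $L$ is fixed. For $A=\bar u+\epsilon\theta$ and $B=\bar u$ we use the affine profile, which satisfies \eqref{hopf} when $\epsilon$ is small. In the variable $v$, all the Gaussian spaces coincide. The generator $\cL_\epsilon$ is polynomial in $\epsilon$, and $\cL_\epsilon-\cL=O(\epsilon)$ as an operator from $\cH^1$ to $\cH^{-1}$. Since $m'=-\epsilon\theta/L$ and $V\theta=0$, \eqref{U} gives $U_\epsilon=\epsilon Q/L+O(\epsilon^2)$. The mean-zero function $\psi_\epsilon=(\varrho_\epsilon-1)/\epsilon$ solves
\[
-\cL^*\psi_\epsilon=\epsilon^{-1}U_\epsilon+(\cL_\epsilon-\cL)^*\psi_\epsilon .
\]

By the static identity in Proposition \ref{kolm}, $\psi_\epsilon$ is bounded in $\cH^1$ as $\epsilon\to0$. The right side is then $Q/L+O(\epsilon)$. Applying the same identity to differences shows that $\psi_\epsilon$ converges in $\cH^1$. Call the limit $\chi/L$. Then $-\cL^*\chi=Q$ and $\la Q,\chi\ra=\cE(\chi)$. In \eqref{J} we have $\theta\cdot F(m)=\theta\cdot F(\bar u)+O(\epsilon^2)$ and $W\theta=O(\epsilon)$, while the mean of $v$ under $\varrho_\epsilon$ is $O(\epsilon)$. This gives the formula for $\kappa_L$.

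The lower bound in \eqref{var} follows from $\la Q,f\ra=-\la\chi,\cL f\ra$, since $\|\mathcal Sf\|_{-1}\lesssim\|f\|_1$.

For the upper bound, the reflection $v(x)\mapsto v(L-x)$ preserves $Q$ and all the norms, and it anticommutes with $\cB$. Replacing $g$ by its odd part therefore does not increase $\cost(g,Q)$. For odd $g$ we have $\la\chi,\cL g\ra=-\la Q,g\ra=0$. Hence
\[
\cE(\chi)=\la Q-\cL g,\chi\ra\lesssim\cost(g,Q)\,\|\chi\|_1.\qedhere
\]
\end{proof}

It remains to construct test functions. Choose orthonormal coordinates in which $V$ is diagonal, with entries $w_\alpha$. We identify a kernel $f=(f_{\alpha_1\dots\alpha_k})$ on $(0,L)^k$, not necessarily symmetric, with the Wick polynomial
\[
\sum_{\alpha_1,\dots,\alpha_k}\int f_{\alpha_1\dots\alpha_k}(\bx)\,\wick{v_{\alpha_1}(x_1)\cdots v_{\alpha_k}(x_k)}\,d\bx .
\]
Only $k\le4$ will occur. Write $|f|_2$ for the $L^2$ norm of a kernel. Then $\|f\|_1\lesssim|\nabla f|_2$ for kernels in $H^1_0$. To bound $\|R\|_{-1}$, it suffices to pair $R$ with kernels $\phi\in H_0^1$ satisfying $|\nabla\phi|_2\le1$, which we extend by zero. The three parts of $\cB$ act as follows.
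\begin{itemize}
\item On the component $(\alpha_1,\dots,\alpha_k)$, $\mathcal T$ acts as $\bw\cdot\nabla$, where $\bw=(w_{\alpha_1},\dots,w_{\alpha_k})$.
\item $\cG f$ is the sum over $i$ of the expressions obtained by replacing $f$ with $\partial_if$ and $v_{\alpha_i}(x_i)$ with $\Gamma_{\alpha_i}(v(x_i),v(x_i))$. So $\la\phi,\cG f\ra$ is a combination of integrals $\int\partial_if(\bx)\,\phi(x_i,\bx)\,d\bx$, in which $x_i$ occurs twice in $\phi$.
\item $\la\phi,\cG^*f\ra$ is a combination of integrals $\iint\partial_x\phi(x,\mathbf y)f(x,x,\mathbf y)\,dx\,d\mathbf y$, in which two variables of $f$ have been identified.
\end{itemize}

Let $K$ be smooth and even, supported in $[-1,1]$, with $\int K=1$. It need not be positive. Put $K_\ell=\ell^{-1}K(\cdot/\ell)$, and let $Z$ be the odd primitive of $K$. In the next lemma, any variables that are not displayed are also integrated in $L^2$.

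\begin{lem}[Trace bounds]\label{traces}
For $\phi\in H_0^1((0,L)^k)$ and $1\le\ell\le L$,
\begin{gather}
|\phi(x,x)|_2^2\lesssim|\phi|_2|\nabla\phi|_2,\qquad \|\phi(x,x)\|_{\dot H^{1/2}(dx)}\lesssim|\nabla\phi|_2,\label{T1}\\
|\sd(x)^{-1/2}\phi(x,x)|_2\le|\nabla\phi|_2,\qquad |\phi(x,y)1_{|x-y|\le\ell}|_2^2\lesssim\ell L\,|\nabla\phi|_2^2,\label{T2}\\
\Big|\phi(x,x)-\int K_\ell(y-x)\phi(x,y)\,dy\Big|_2^2\lesssim\ell\,|\nabla\phi|_2^2,\label{T3}\\
|\phi(x,x,y)1_{|x-y|\le2\ell}|_2^2\lesssim\ell\log L\,|\nabla\phi|_2^2.\label{T4}
\end{gather}
Consequently, every kernel $f\in H^1_0$ satisfies
\begin{equation}\label{half}
\|\cG f\|_{-1}^2+\|\cG^*f\|_{-1}^2\lesssim|f|_2|\nabla f|_2 .
\end{equation}
\end{lem}

\begin{proof}
The second bound in \eqref{T1} is the trace theorem for a line in $\R^2$. The first bound in \eqref{T1}, as well as \eqref{T2} and \eqref{T3}, follows by fixing $x$, integrating the derivative in the second variable, and using Cauchy--Schwarz.

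For \eqref{T4}, fix the first variable. A function in $H_0^1((0,L)^2)$ with unit Dirichlet energy has mean $O(\sqrt{\log L})$ on every unit circle, as one sees by integrating in the radial direction. By the local trace and Poincar\'e inequalities, its squared $L^2$ norm on any unit segment is then $O(\log L)$. Summing over $O(\ell)$ segments and integrating in the first variable gives \eqref{T4}.

In \eqref{half}, the bound on $\cG^*f$ is the first part of \eqref{T1} applied to $f$. The bound on $\cG f$ follows from the second part, since
\[
\Big|\int f'\psi\Big|\lesssim\|f\|_{\dot H^{1/2}}\|\psi\|_{\dot H^{1/2}}\qquad\text{and}\qquad\|f\|_{\dot H^{1/2}}^2\lesssim|f|_2|f'|_2.\qedhere
\]
\end{proof}

Our kernels will first be defined without regard to the boundary condition. For a smooth kernel $\tilde f$, let $[\tilde f]$ be the supremum of its $L^2$ norms over the slices $\{x_i=s\}\cap(0,L)^k$. The \emph{cutoff of $\tilde f$ at width $b$} is the kernel $f=\tilde f\prod_i\min\{1,\sd(x_i)/b\}\in H_0^1$. It satisfies
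\begin{equation}\label{cut}
|\nabla f|_2\lesssim|\nabla\tilde f|_2+b^{-1/2}[\tilde f],\qquad \|\mathcal Tf-\bw\cdot\nabla\tilde f\|_{-1}\lesssim|f-\tilde f|_2\lesssim b^{1/2}[\tilde f].
\end{equation}
When $b=1$, consider a term of $\cG f$ in which $\partial_i$ falls on the cutoff. It is supported on $\{\sd(x_i)\le1\}$, so by \eqref{T2} its $\|\cdot\|_{-1}$ norm is $O([\tilde f])$. We call these the \emph{boundary terms} of $\cG f$.

\begin{lem}[Transport to the boundary]\label{transport}
Let $R$ be a smooth kernel on $\R^k$, with $k\in\{2,3\}$, whose components with $\bw=0$ vanish. Suppose that on every hyperplane $\{x_i=s\}$ the $L^2$ norms of $R$ and $\nabla R$ are $O(M)$ and $O(L^{-2/3}M)$ respectively. Then there is a kernel $g\in H^1_0((0,L)^k)$ with
\[
\cost(g,R)\lesssim L^{7/6}M .
\]
\end{lem}

\begin{proof}
We treat each nonzero component separately. Choose $i$ such that the $i$th entry $w$ of $\bw$ is nonzero, and put
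\[
\tilde g(\bx)=\int_0^{x_i/w}R(\bx-t\bw)\,dt .
\]
Then $\bw\cdot\nabla\tilde g=R$. On the cube we have $|x_i/w|\lesssim L$, so Minkowski's inequality gives $[\tilde g]\lesssim LM$ and $|\tilde g|_2\lesssim L^{3/2}M$.

The gradient of $\tilde g$ consists of the corresponding integral of $\nabla R$ and an endpoint term. The latter has norm $O(M)$ on each slice $\{x_i=s\}$. Hence
\[
|\nabla\tilde g|_2\lesssim L^{3/2}L^{-2/3}M+L^{1/2}M\lesssim L^{5/6}M.
\]
Let $g$ be the cutoff of $\tilde g$ at width $L^{1/3}$. By \eqref{cut}, $|\nabla g|_2\lesssim L^{5/6}M$ and $\|\mathcal Tg-R\|_{-1}\lesssim L^{7/6}M$. By \eqref{half}, the nonlinear terms are $O\big((L^{3/2}L^{5/6})^{1/2}M\big)=O(L^{7/6}M)$.
\end{proof}

Next we consider the energy of a single mode at wavelengths above $\ell$. Let $I^\alpha_\ell$ be the kernel $K_\ell(x-y)$ in the component $(\alpha,\alpha)$. We allow two choices of weight:
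\begin{equation}\label{weights}
\psi(s)=1\ \text{ with }K(0)\ne0,\qquad\text{or}\qquad\psi(s)=\frac s{2L}\ \text{ with }K(0)=0 .
\end{equation}
In both cases $\psi'$ is a constant.

\begin{lem}[Energy of long waves]\label{quad}
Let $\sqrt L\le\ell\le L$, and let $f_2$ be the cutoff at width $1$ of $\tilde f_2=\psi(x+y)I^\alpha_\ell$. Then
\[
\cost\big(f_2,\ 2w_\alpha\psi'I_\ell^\alpha+R_3\big)^2\lesssim\ell^{-1},
\]
where
\[
R_3=2\iint\psi(x+y)K_\ell'(x-y)\,\wick{\Gamma_\alpha(v(x),v(x))\,v_\alpha(y)}\,dx\,dy .
\]
If $\psi=1$ and $\Lambda_{\alpha\alpha}\ne0$, then $|\la Q,f_2\ra|\gtrsim L/\ell$.
\end{lem}

\begin{proof}
We have $[\tilde f_2]^2\lesssim\ell^{-1}$ and $|\nabla\tilde f_2|_2^2\lesssim L\ell^{-3}\le\ell^{-1}$. Also $\bw\cdot\nabla\tilde f_2=2w_\alpha\psi'I^\alpha_\ell$. So \eqref{cut} takes care of $\|f_2\|_1$ and $\mathcal Tf_2$. The squared norms of the boundary terms of $\cG f_2$ are $O(\ell^{-1})$.

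Apart from the boundary term, $\partial_xf_2$ differs from $\psi K_\ell'$ by a kernel of squared norm $O(\ell^{-3}+L^{-1}\ell^{-1})=O(L^{-1}\ell^{-1})$. By the first bound in \eqref{T2}, its contribution to $\cG f_2$ has squared $\|\cdot\|_{-1}$ norm $O(\ell^{-1})$. Since $f_2$ is symmetric, what remains of $\cG f_2$ is $R_3$.

Finally, $\la\phi,\cG^*f_2\ra$ is a combination of the integrals $\int\phi'(x)f_2(x,x)\,dx$. These vanish if $K(0)=0$. If $\psi=1$, then $f_2(x,x)=K(0)/\ell$ on $[1,L-1]$. Since $\int\phi'=0$, the integrals are $O(\ell^{-1})$.

The last claim follows from $\la Q,f_2\ra=2\Lambda_{\alpha\alpha}\int f_2(x,x)\,dx$.
\end{proof}

Let $Q_\ell$ be the kernel with components $\Lambda_{\alpha\beta}K_\ell(x-y)$. By \eqref{T3} and Cauchy--Schwarz,
\begin{equation}\label{Ql}
\|Q-Q_\ell\|_{-1}^2\lesssim L\ell .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
Differentiability was shown in Proposition \ref{lr}. We prove the three bounds in order.

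\medskip\noindent\textit{Step 1: the lower bound.}
Choose the coordinates so that $w_\alpha\ne0$ and $\Lambda_{\alpha\alpha}\ne0$ for some $\alpha$. Apply Lemma \ref{quad} with $\psi=1$ and $\ell=L^{5/6}$. Put $\ell'=L^{2/3}$, and let $R$ be the kernel with components
\[
R_{\beta\gamma\alpha}(x,z,y)=2\Gamma_{\alpha\beta\gamma}\,K_{\ell'}(z-x)\,K_\ell'(x-y)
\]
for all $\beta,\gamma$. By \eqref{T3},
\[
\|R_3-R\|_{-1}^2\lesssim\ell'\cdot L\ell^{-3}=L^{5/3}\ell^{-3}=\ell^{-1}.
\]
Every component of $R$ contains the index $\alpha$, and so has $\bw\ne0$. Thus Lemma \ref{transport} applies with $M^2=(\ell')^{-1}\ell^{-3}$. It gives a cubic kernel $g$ with
\[
\cost(g,R)^2\lesssim L^{7/3}(\ell')^{-1}\ell^{-3}=\ell^{-1}.
\]
Put $f=f_2-g$. Then $\cost(f,0)^2\lesssim\ell^{-1}$. Since $g$ is orthogonal to $Q$, we also have $|\la Q,f\ra|\gtrsim L/\ell$. By \eqref{var}, $\cE(\chi)\gtrsim L^2/\ell$. Hence $\kappa_L\gtrsim L/\ell=L^{1/6}$.

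\medskip\noindent\textit{Step 2: the polynomial upper bound.}
If $\Lambda_0=0$, then the components of $Q_\ell$ with $\bw=0$ vanish. Take $\ell=L^{2/3}$. Lemma \ref{transport}, with $M=L^{-1/3}$, gives $g$ with $\cost(g,Q_\ell)^2\lesssim L^{5/3}$. By \eqref{Ql} and \eqref{var}, $\cE(\chi)\lesssim L^{5/3}$. Hence $\kappa_L\lesssim L^{2/3}$.

\medskip\noindent\textit{Step 3: the logarithmic upper bound.}
Now $\Lambda_{\alpha\beta}=0$ whenever $w_\alpha=w_\beta$. Let $g$ be the cutoff at width $1$ of the kernel
\[
\tilde g_{\alpha\beta}(x,y)=\frac{\Lambda_{\alpha\beta}}{w_\alpha-w_\beta}\,Z(x-y),
\]
where the components with $w_\alpha=w_\beta$ are set to zero. Then $\bw\cdot\nabla\tilde g=Q_1$ and $[\tilde g]^2+|\nabla\tilde g|_2^2\lesssim L$. We have $\cG^*g=0$, because $Z(0)=0$. Apart from its boundary terms, $\cG g$ involves only $\nabla\tilde g$, which is bounded and supported on $\{|x-y|\le1\}$. So \eqref{T4} gives $\|\cG g\|_{-1}^2\lesssim L\log L$. Together with \eqref{cut} and \eqref{Ql}, this shows that $\cost(g,Q)^2\lesssim L\log L$. Hence $\kappa_L\lesssim\log L$.
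\end{proof}

In the setting of Theorem \ref{main3}, the term $R_3$ can be removed more efficiently. It then only describes the displacement of sound by the heat mode, and this can be compensated locally.

\begin{proof}[Proof of Theorem \ref{main3}]
Here $\Gamma_\alpha(v,v)=2\gamma_\alpha v_0v_\alpha$ for $\alpha\ge1$, and $Q_\ell=\sum_{\alpha\ge1}\gamma_\alpha I_\ell^\alpha$. Put $\ell=\sqrt{L\log L}$, so that $L\ell^{-3}\log L=\ell^{-1}$.

\medskip\noindent\textit{Step 1: the cubic correction.}
Fix $\alpha\ge1$ and either weight in \eqref{weights}. We construct a cubic kernel $f_3$ with
\begin{equation}\label{f3}
\cost(f_3,-R_3)^2\lesssim\ell^{-1}.
\end{equation}
Write $\psi$ for $\psi(x+y)$. Since $K'_\ell$ is odd, $R_3$ has the kernel
\[
2\gamma_\alpha\psi K'_\ell(x-y)\big[\delta(z-x)-\delta(z-y)\big]
\]
in the component $(\alpha,\alpha,0)$, with variables $(x,y,z)$. In the same component, let $f_3$ be the cutoff at width $1$ of
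\[
\tilde f_3=\frac{2\gamma_\alpha}{w_\alpha}\,\psi K_\ell'(x-y)\big[Z(z-x)-Z(z-y)\big].
\]
This kernel is $O(\ell^{-2})$. It is supported in the tube where $x,y,z$ are within $2\ell$ of each other, which has volume $O(L\ell^2)$. In particular $[\tilde f_3]^2\lesssim\ell^{-2}$.

Each $\partial_i\tilde f_3$ is a sum of two parts. The first is $O(\ell^{-3})$ on the tube, and has squared norm $O(L\ell^{-4})$. The second is $O(\ell^{-2})$ and is supported where another variable lies within distance $1$ of the differentiated one; it has squared norm $O(L\ell^{-3})$. So $\|f_3\|_1^2\lesssim\ell^{-1}$ by \eqref{cut}. Apply \eqref{T4} at scale $\ell$ to the first part and at scale $1$ to the second. Including the boundary terms, we obtain
\[
\|\cG f_3\|_{-1}^2\lesssim L\ell^{-4}\cdot\ell\log L+L\ell^{-3}\log L+\ell^{-2}\lesssim\ell^{-1}.
\]
The restriction of $f_3$ to any of the three diagonal planes has squared norm $O(L\ell^{-3})$. This bounds $\|\cG^*f_3\|_{-1}^2$.

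For the transport term, $\bw\cdot\nabla=w_\alpha(\partial_x+\partial_y)$, and therefore
\begin{align*}
R_3+\bw\cdot\nabla\tilde f_3={}&2\gamma_\alpha\psi K'_\ell(x-y)\big[(\delta-K)(z-x)-(\delta-K)(z-y)\big]\\
&+4\gamma_\alpha\psi'K_\ell'(x-y)\big[Z(z-x)-Z(z-y)\big].
\end{align*}
By \eqref{T3} at scale $1$, the first line has squared $\|\cdot\|_{-1}$ norm $O(L\ell^{-3})$. The second line has squared $L^2$ norm $O(L^{-1}\ell^{-2})$ and is supported on $\{|x-y|\le\ell\}$. By \eqref{T2}, its squared $\|\cdot\|_{-1}$ norm is $O(\ell^{-1})$. With \eqref{cut}, this proves \eqref{f3}.

\medskip\noindent\textit{Step 2: conclusion.}
By Lemma \ref{quad} and \eqref{f3}, the function $f^\alpha=f_2+f_3$ satisfies
\[
\cost(f^\alpha,2w_\alpha\psi'I^\alpha_\ell)^2\lesssim\ell^{-1}.
\]
For the lower bound, take $\psi=1$ and an index with $\gamma_\alpha\ne0$. Then $|\la Q,f^\alpha\ra|\gtrsim L/\ell$, and \eqref{var} gives $\kappa_L\gtrsim L/\ell=\sqrt{L/\log L}$.

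For the upper bound, take the second weight and put $g=\sum_{\alpha\ge1}(\gamma_\alpha L/w_\alpha)f^\alpha$. Then $\cost(g,Q_\ell)^2\lesssim L^2/\ell$. By \eqref{Ql} and \eqref{var},
\[
\kappa_L\lesssim L/\ell+\ell\lesssim\sqrt{L\log L}.\qedhere
\]
\end{proof}

\begin{rk}\label{gap}
The following heuristic explains the gap in Theorem \ref{main2}. Estimate \eqref{half} only shows that a wave of length $\ell$ survives for a time of order $\ell$, whereas KPZ scaling predicts $\ell^{3/2}$. This costs a factor $L^{2/3}$ in the damping of long sound waves, in place of the predicted $L^{1/3}$. With the predicted damping, Step 1 in the proof of Theorem \ref{main2} would work with $\ell=L^{2/3}$ and give $\kappa_L\gtrsim L^{1/3}$. We have not been able to prove such an estimate.
\end{rk}

\end{document}
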